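\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathfrak{X}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[An exponential bound on triangulations]{An exponential bound on triangulations of the 3-sphere and of link complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Triangulations, enumeration, hyperbolic knots, orbifolds, Ricci flow}

\begin{abstract}
We prove that the number of triangulations of the $3$-sphere with $m$ tetrahedra grows at most exponentially in $m$. The same bound holds for the triangulations of all link complements taken together. The proof takes a triangulation apart by a Ricci flow on orbifolds, modified so that the geometry stays bounded and so that almost nothing moves where the metric is already hyperbolic. The entire history of this process has size $O(m)$, and it can be rebuilt by local rules from a planar graph.
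\end{abstract}

\maketitle

\section{Introduction}

In how many ways can the $3$-sphere be assembled from $m$ tetrahedra? For the $2$-sphere the answer is exponential in the number of triangles, by Tutte \cite{Tut}. Whether the same holds in dimension three was asked by Ambj{\o}rn, Durhuus and Jonsson \cite{ADJ}, whose model of quantum gravity needs such a bound in order to converge. Gromov \cite{Gro} asked the question for every fixed manifold.

Exponential bounds are known for special classes. Durhuus and Jonsson \cite{DJ} proved one for locally constructible spheres, but Benedetti and Ziegler \cite{BZ} showed that not every triangulated $3$-sphere is locally constructible. Adiprasito and Benedetti \cite{AdB} proved one for geometric triangulations of space forms with bounded geometry. To our knowledge, all earlier bounds for arbitrary triangulations of $S^3$ have the form $m^{cm}$. This is the true order of growth when the manifold is allowed to vary \cite{CP}.

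The same count arises in algorithmic topology. Kalelkar and Raghunath \cite{KR} use the thick-thin decomposition to bound the number of Pachner moves between geometric ideal triangulations with dihedral angles at least $\theta_0$. They then compare hyperbolic knots by listing triangulations. They also note that only finitely many knots of volume at most $V$ have such a triangulation, because there are finitely many gluings of a given number of tetrahedra. We show that the lists in question have exponential size in the number of tetrahedra, with no geometric hypothesis.

A triangulation is a collection of tetrahedra with their faces paired, up to combinatorial isomorphism. It need not be simplicial. For a link complement we allow both ideal and material vertices.

\begin{theorem}\label{main1}
There is a constant $C$ such that $S^3$ has at most $C^m$ triangulations with $m$ tetrahedra.
\end{theorem}

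This is the case of the empty link in the following statement.

\begin{theorem}\label{main2}
There is a constant $C$ such that at most $C^m$ triangulations with $m$ tetrahedra triangulate the complement of some link in $S^3$.
\end{theorem}

\begin{corollary}\label{cor}
At most $C^m$ knots have a complement that can be triangulated with $m$ tetrahedra. At most $C(s)^V$ hyperbolic link complements have volume at most $V$ and systole at least $s$.
\end{corollary}

In contrast, the finite covers of a suitable hyperbolic $3$-manifold give $V^{cV}$ manifolds of volume at most $V$ with systole bounded below; compare \cite{BGLM}.

The idea is to run the Ricci flow from a metric of bounded geometry and volume $O(m)$, and to let the loss of normalised volume pay for all changes of shape. There are three obstacles. First, the flow collapses. We cut collapsing regions along tori and close the cuts with orbifold solid tori, which lowers the volume. Second, the resulting orbifolds may be bad. We remove small bad suborbifolds by minimal surface methods, and show that the flow does not notice large ones. Third, an almost hyperbolic region can drift for a long time while losing very little volume. We slow the flow down in such regions.

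The Ricci flow theory that we use is due to Perelman \cite{P1,P2}, Kleiner and Lott \cite{KLo,KL} and Bamler and Kleiner \cite{BK}. We also borrow a conformal deformation of the kind used by Lohkamp \cite{Loh}, collars in the style of Mantoulidis and Schoen \cite{MS}, and Yang's idea of a Ricci flow with variable speed \cite{Yan}. The last counting step is a version of the encoding in \cite{STT,DJ}.

\begin{remark}
The constant $C$ comes from compactness arguments, and we do not estimate it. We do not answer Gromov's question for other closed manifolds. The proof uses two properties of $S^3$: closed surfaces separate it, and it has no negatively curved metric.
\end{remark}

\section{Caps and model flows}

In this section we describe the caps used in all our cuts. We then attach a canonical flow to each complete orbifold in a certain compact class, and study its thin part. The important point is that the constants in Lemma \ref{thin} do not depend on the class. This is what will stop the geometry from deteriorating.

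\subsection{Caps}
Fix a large odd integer $n$. Its size is determined in this subsection. A constant is \emph{absolute} if it depends only on $n$.

\begin{definition}
An \emph{orbifold} is an oriented Riemannian $3$-orbifold locally modelled on $\R^3/\Z_n$, where $\Z_n$ acts by rotations. Its singular locus is denoted by $\Sigma$, and its \emph{exterior} is the complement of a tubular neighbourhood of $\Sigma$. A closed orbifold is \emph{admissible} if the exterior of each component embeds in $S^3$. A sphere meeting $\Sigma$ transversally in one point is a \emph{teardrop}, and one meeting it in two points is a \emph{football}. Teardrops are the only possible bad $2$-suborbifolds.

The \emph{scale} $\rho(x)$ is the supremum of the $r\le1$ such that $B(x,r)$ is relatively compact, $|\nabla^j\Rm|\le r^{-2-j}$ on it for $j\le10$, and $\vol B(y,s)\ge s^3/n$ whenever $d(x,y)+s\le r$. It is a $1$-Lipschitz function.
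\end{definition}

A \emph{model collar} is $T^2\times[0,1]$ with a metric $ds^2+a^2dx^2+b^2dy^2$. Here $T^2$ is the quotient of $\R^2$ by any lattice, and $(a,b)$ is $(1,1)$, $(r,1)$ or $(\sinh r,\cosh r)$, where $r=\mathrm{const}\pm s\ge1$. We write $R$ for scalar curvature.

\begin{lemma}\label{cap}
There are $\delta_0,\ell_0>0$, independent of $n$, with the following property. Let $g$ be $2\delta_0$-close in $C^2$ to a model collar $h$. Let $\alpha\in\{2\pi,2\pi/n\}$ and let $\gamma$ be a slope of length $\ell\le\ell_0\alpha$. Then there is a metric $g'$ on some $T^2\times[0,s_1)$, agreeing with $g$ to infinite order at $s=0$, such that
\begin{equation}\label{mono}
R(g')\ge R(g),\qquad dV_{g'}\le dV_g .
\end{equation}
Its completion is a solid torus with meridian $\gamma$ and cone angle $\alpha$. The derivatives of its curvature are bounded at scale $\ell/\alpha$ in terms of the derivatives of $g$. Near the core $R(g')$ is comparable to $(\alpha/\ell)^2$, and the length of the core is comparable to $\operatorname{area}(T^2)/\ell$.
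\end{lemma}

\begin{proof}
Let $v=e^{-B/s}$ with $B$ large, so that $\Delta v\ge Bv$ for all metrics near $h$. For $u=1-\eta v$ with $\eta$ small,
\[
R(u^4g)=u^{-5}(Ru-8\Delta u)\ge R+\eta v .
\]
So $u^4g$ satisfies \eqref{mono}, with a definite margin on $s\ge1/4$. If $\delta_0$ is small, we may interpolate from $u^4g$ to $u^4h$ on $1/4\le s\le1/2$.

Beyond $s=1/2$ the metric is $T^2$-invariant. Let $t$ be arclength from there, and multiply lengths along the $\gamma$-circles by a function $\psi(t)\le1$. By the curvature formula for circle bundles, $R$ increases by at least $-2(\psi''+q\psi')/\psi$. Here $q$ is the logarithmic derivative of the product of the area of the torus and the length of $\gamma$, so $q$ is bounded.

Fix a smooth concave function $\Psi$, equal to $1$ for $x\le0$ and to $\frac32\sin(1-x)$ on $[\frac12,1]$, with $\Psi''\le-c|\Psi'|$ on $[0,\frac34]$. Put $\psi(t)=\Psi(t/\lambda)$. For small $\lambda$ the increase in $R$ is nonnegative for $t\le3\lambda/4$, and at least $\lambda^{-2}$ on $[\lambda/2,3\lambda/4]$. On this last interval interpolate from $u^4h$ to a product metric, which changes $R$ by $O(\lambda^{-1})$. Near $t=\lambda$ the metric is then locally the product of a line and a spherical cone, whose angle is comparable to $\ell/\lambda$. Choose $\lambda$ to make this angle $\alpha$.
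\end{proof}

Take $n\ge2/\ell_0$. Then the lemma applies, after scaling, to the region between small radii $r$ and $2r$ about a singular circle, with $\gamma$ the meridian and $\alpha=2\pi$. We call this \emph{erasing} the circle. It changes the underlying metric by an absolute bilipschitz factor.

A \emph{neck} is a region which after scaling is $\delta_0$-close in $C^{30}$ to $F\times[-10,10]$, where $F$ is the unit sphere or its quotient by $\Z_n$. A neck can be cut and both sides capped subject to \eqref{mono}: after the first step of the proof above the metric is a warped product, which we close up with a concave profile.

A \emph{thin torus} is a region which after scaling is $\delta_0$-close in $C^{30}$ to two adjacent flat model collars having a slope of length at most $\pi\ell_0/n$. We \emph{cut} it by applying Lemma \ref{cap} to both sides with $\alpha=2\pi/n$.

These cuts replace the exterior by its connected summands, or cut it along an annulus or a torus. So they preserve admissibility.

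\begin{lemma}\label{refill}
If $n$ is large, the following holds. Let $O\ne\emptyset$ be admissible, with a given lower bound on $\rho$ and with $|\Ric+2g|$ sufficiently small. Then Lemma \ref{cap} applies with $\alpha=2\pi$ to the region between radii $1$ and $2$ about some singular circle, for a slope that gives an admissible orbifold.
\end{lemma}

\begin{proof}
Define $r_n$ by $(2\pi/n)\sinh r_n=\mu/2$, where $\mu$ is a Margulis constant. Two rotations of order $n\ge7$ that generate a discrete elementary group have the same axis. So in a hyperbolic orbifold the tubes of radius $r_n$ about $\Sigma$ are embedded and disjoint. By compactness the same holds in $O$, and in Fermi coordinates the tubes are as $C^2$-close to hyperbolic tubes as we wish.

By Fox's theorem \cite{Fox}, the exterior of a component of $O$ has a Dehn filling equal to $S^3$. Suppose that all its filling slopes have length greater than $7$ at radius $r_n-2$. Since $r_n$ is large, we can interpolate between radii $r_n$ and $r_n-2$ to exact hyperbolic cusps, keeping the curvature negative. The Gromov--Thurston $2\pi$ construction \cite{BH} then gives a negatively curved metric on $S^3$, which is absurd.

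So some filling slope has length at most $7$ at radius $r_n-2$. At radius $2$ its length is at most $30/\cosh(r_n-2)$, which is less than $2\pi\ell_0$ for large $n$.
\end{proof}

We call this operation \emph{refilling}.

\subsection{Model flows}
We use the following facts about singular Ricci flows. The \emph{quasi-parabolic metric} on a Ricci flow spacetime is $(1+R^2)^{1/2}g+(1+R^2)dt^2$.

\begin{theorem}\label{quoted}
A closed oriented Riemannian $3$-manifold $M$ is the initial slice of a Ricci flow spacetime $\M$ over $[0,1]$, which is a limit of flows with surgery. The constants in (1) and (2) depend only on bounds for the geometry of $M$.
\begin{enumerate}
\item The quasi-parabolic metric is complete and has bounded geometry. Each $p\in\M$ is joined to $M$ by a time-preserving curve whose length is bounded in terms of $R(p)$ \cite{KL}.
\item Hamilton--Ivey pinching holds. For every $\epsilon$, the flow near a point of large enough curvature is $\epsilon$-close, after scaling, to a $\kappa$-solution \cite{KL}.
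\item All but finitely many points in each component of a time slice flow back to time $0$ \cite{KL}.
\item If two spacetimes are $0$-complete (that is, incomplete only where $R\to\infty$) and satisfy (2), then every isometry of their initial slices extends uniquely to the spacetimes. The initial slices need not be compact \cite{BK}.
\item For every $A$ there are $\bar r$ and $C_j$, \emph{independent of $M$}, with the following property. Let $r\le\bar r$, and let $B(x,r)\subset\M_1$ be relatively compact, with $|\Rm|\le r^{-2}$ and volume at least $r^3/A$. Then $B(x,Ar)$ is relatively compact and $|\nabla^j\Rm|\le C_jr^{-2-j}$ on it.
\end{enumerate}
\end{theorem}

Part (5) is \cite[6.3(c) and 6.8]{P2} together with Shi's estimates, in the limit as the surgery scale tends to zero. Perelman's statements are scale invariant, so his normalisation of the initial metric is no restriction.

\begin{definition}
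Given $S$ and a sequence $K_j$, let $\X$ be the space of complete connected pointed orbifolds without teardrops such that $R\ge0$, $|\nabla^j\Rm|\le K_j$, $\rho\ge1/K_0$, and
\begin{equation}\label{sob}
\|f\|_{L^6}^2\le S\int 4|\nabla f|^2+(R+1)f^2
\end{equation}
for compactly supported $f$. It is compact in the pointed smooth topology.
\end{definition}

\begin{lemma}\label{model}
Each $X\in\X$ is the initial slice of an orbifold Ricci flow spacetime $\M(X)$ with $R\ge0$ which satisfies (1), (2) and (5) on a manifold cover. Isometries extend uniquely to these flows, and $\M(X)$ depends continuously on $X$.
\end{lemma}

\begin{proof}
First let $O=M/\Gamma$, with $M$ closed and $\Gamma$ finite. By (4), $\Gamma$ acts on $\M$, and we take the quotient. By (3), every axis of rotation contains points that flow back to time $0$. Since $n$ is odd, all nontrivial local groups are therefore $\Z_n$. Also by (3), the points that do not flow back lie on countably many curves, so $\pi_1M\to\pi_1\M$ is an isomorphism by general position. Thus finite covers of $M$ extend over $\M$, and by (4) the extensions are the flows of those covers. Hence the flow of $O$ does not depend on $M$.

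Now exhaust $X$ by compact suborbifolds whose boundaries have uniformly bounded geometry. Having no bad suborbifolds, they are finitely covered by manifolds \cite[Corollary 1.3]{BLP}. So are their doubles. This gives closed quotients $O_i=M_i/\Gamma_i$ of uniformly bounded geometry converging to $X$. Along a subsequence the $M_i$ converge equivariantly to a cover $\widetilde X$ of $X$, and by (1) their flows converge to a $0$-complete spacetime; compare \cite{Lai}.

The initial slice of the limit is just $\widetilde X$, because two points of $M_i$ at bounded spacetime distance are at bounded distance in $M_i$. To see this, join closely spaced points of a connecting path to $M_i$ by the curves in (1). By \cite[8.3(b)]{P1}, the distance between two neighbouring curves shrinks at a bounded rate, so it is bounded at time $0$.

By (4) the limit depends only on $\widetilde X$. Its quotient is $\M(X)$. Given a second sequence $O_i'\to X$, double a large region common to $O_i$ and $O_i'$. Both $M_i$ and $M_i'$ induce covers of this double, and by the first paragraph they define the same flow on it. So $\M(X)$ is independent of all choices. Continuity follows by a diagonal argument. Finally, the infimum of $R$ over these flows is attained, by compactness, so $R\ge0$ by the maximum principle.
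\end{proof}

\subsection{The thin part}

\begin{lemma}\label{noncollapse}
The flows $\M(X)$ are $\kappa$-noncollapsed, where $\kappa$ depends only on $S$. At times $t\ge1/2$, the curvature threshold in (2) depends only on $S$ and $\epsilon$.
\end{lemma}

\begin{proof}
Let $l$ be Perelman's reduced distance from a point at time $t$; for orbifolds see \cite{KLo}. By (2), $|\nabla R|\le C(R+1)^{3/2}$ and $|\partial_tR|\le C(R+1)^2$. So along a time-preserving curve $\gamma$, the function $\log(R+1)$ changes by at most $C\int(R+1+|\gamma'|^2)$. Curves of bounded $\mathcal L$-length therefore stay in a compact set, and \cite[\S7]{P1} applies as it does to smooth flows.

On $X$ we have $l\ge0$. The function $\phi=e^{-l/2}$ lies in $L^2$ and satisfies $-4\Delta\phi+R\phi\le(3-l)\phi/t$ weakly \cite[(7.14)]{P1}. By \eqref{sob} and H\"older's inequality,
\[
\|\phi\|_{L^6}^2\le\frac St\int(4-l)\phi^2\le\frac{4S}t\vol\{l<4\}^{2/3}\,\|\phi\|_{L^6}^2 .
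\]
So the reduced volume at time $0$ is at least $e^{-4}(16\pi S)^{-3/2}$. Noncollapsing follows from \cite[7.3]{P1}.

The second assertion is the canonical neighbourhood theorem \cite[12.1]{P1}, applied on the manifold cover. Its threshold depends only on $\kappa$, $\epsilon$ and the pinching, and the pinching is universal for $t\ge1/2$. Its proof applies to singular flows as in \cite[\S4]{Lai}: the threshold already given by (2) makes the point-picking terminate, and $0$-completeness supplies the parabolic neighbourhoods on which the curvature is bounded.
\end{proof}

Orbifold $\kappa$-solutions are described in \cite{KLo}. It follows that a point above the threshold is the centre of a neck, or lies in a cap bounded by a neck, or lies in a closed component. The last two have bounded size at their own scale. A cap is $B^3$ or $B^3/\Z_n$, unless the model is a $\Z_2$-quotient of a cylinder.

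To \emph{cut at level $\Lambda$} is to cut along a maximal disjoint family of necks with $R\ge\Lambda$ at their centres, and to discard the pieces containing a point with $R\ge C_0\Lambda$. By this description, if $C_0=C_0(S)$ is large then the discarded pieces have bounded size at their own scale.

\begin{lemma}\label{thin}
There are absolute constants $r_0$ and $C_1$, independent of $S$ and $K_j$, with the following property. Let $x\in\M(X)_1$ have $\rho(x)<r_0$. Then the ball of radius $C_1$ about $x$ in the metric $\rho^{-2}g$ contains a point with $R\ge\rho^{-2}/C_1$, or a thin torus, or a whole closed component.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $r_0\to0$ and $C_1\to\infty$, and rescale by $\rho(x)^{-1}$. By (5), a subsequence converges smoothly to a complete orbifold $Y$. By pinching, $Y$ has nonnegative curvature. It must be flat and noncompact, since otherwise the first or the third alternative would hold. It is not $\R^3$ or $\R^3/\Z_n$, since otherwise $\rho(x)$ would have been larger.

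So $Y=\R^3/\Gamma$, where $\Gamma$ acts cocompactly on an invariant line or plane, and all axes of rotation have the odd order $n\ge7$. In the case of a plane, $Y$ has an end $T^2\times[0,\infty)$. In the case of a line, $\Gamma$ consists of screw motions about it. The torus at radius $r$ then has area $O(r)$, hence a slope of length $O(\sqrt r)$. In both cases $Y$ contains a thin torus at a large scale. So do the approximating orbifolds, a contradiction.
\end{proof}

\section{A process of linear total size}

We now construct a process that reduces an admissible orbifold to the empty set. Hyperbolic regions will have curvature $-\sigma$, where $\sigma$ is very small. The constants are chosen in the order
\[
n,\quad c_0,\ c_1,\quad S,\quad \rho_0,\quad \tau,\quad (K_j),\quad A,\quad a,\quad \sigma,\quad \delta .
\]
None of them depends on the size of the orbifold.

\subsection{The slowed flow}

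\begin{definition}
Put $E=\Ric+2\sigma g$ and $Q=\sum_{j\le40}|\nabla^j\Rm|^2$. A point of a closed orbifold is \emph{bad} if $|E|\ge\delta$ there. Let $N_r$ be the $r$-neighbourhood of the bad set, and put $b=\vol N_1$. The orbifold is \emph{regular} if $R\ge-7\sigma$ everywhere and $Q\le1$ outside $N_{1/\sigma}$. Its \emph{potential} is
\[
P=\int z^2\,dV,\qquad z=(2\sigma-R)_+ .
\]
\end{definition}

Changes satisfying \eqref{mono} do not increase $P$.

Given a regular orbifold, solve $\sigma w-\Delta w=L\cdot\mathbf 1_{N_1}$. Here the constant $L$ is so large that $w\ge2$ on $N_{1/\delta}$. It depends only on $\sigma$, $\delta$ and bounds for the geometry. Put $\chi=f(w)$, where $f$ is smooth and concave, $f(0)=0$, and $f=1$ on $[2,\infty)$. Integrating the equation gives
\begin{equation}\label{cost}
\int\chi\,dV\le Cb .
\end{equation}

Outside $N_1$ the function $G=\sigma^{-1}|\nabla\log w|^2$ satisfies $\Delta\log w=\sigma(1-G)$. Bochner's formula with a cutoff \cite{CY} gives $(G-1)^2\le6G+o(1)$ at a maximum, where $o(1)$ refers to $\delta\to0$. So $G<9$ outside $N_{1/\delta}$. Hence
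\begin{equation}\label{chi}
|\nabla\chi|^2\le10\sigma\chi^2,\qquad \Delta\chi\le\tfrac32\sigma\chi,
\end{equation}
with room to spare. Elliptic estimates give $|\nabla^j\chi|\le C\sqrt\sigma\,\chi$ for $1\le j\le42$.

A \emph{phase} is a solution, for time at most $1$, of the \emph{slowed flow}
\begin{equation}\label{flow}
\partial_tg=-2\chi E+\mathcal L_{\chi W}g .
\end{equation}
The function $\chi$ is fixed during the phase, and $W$ is DeTurck's vector field for a background $\bar g(t)$ of bounded geometry close to $g$. The background near the bad set is specified below. Outside $N_{3/\sigma}$ we take it constant in time, patched together from hyperbolic charts, so that $g(0)-\bar g=o(1)$ there.

On a unit ball $\chi$ is constant up to a factor $2$, so \eqref{flow} becomes uniformly parabolic there after rescaling time. Thus the maximum principle for $|g-\bar g|^2$ and the Schauder estimates hold with constants independent of $\inf\chi$. With an exponential weight, they show that $g-\bar g$ stays $o(1)$ in $C^{40}$ and bounded in $C^{41}$ outside $N_{1/(2\delta)}$. In particular $E=o(1)$ there, and the bounds on $\chi$ persist.

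\begin{lemma}\label{monotone}
A phase preserves regularity, and during it
\[
\frac{dP}{dt}\le-\frac19\int\chi z|E|^2\,dV .
\]
\end{lemma}

\begin{proof}
Ignore the diffeomorphisms generated by $\chi W$. Let $y=R+6\sigma$ be the trace of $E$, and $E^\circ$ its traceless part. Then $\operatorname{div}E=\frac12\nabla y$, $\partial_t\,dV=-\chi y\,dV$, and
\[
\partial_tR=2\Delta(\chi y)-2\operatorname{div}\operatorname{div}(\chi E)+2\chi(|E|^2-2\sigma y).
\]
Since $z=(8\sigma-y)_+$, integration by parts gives
\[
\frac{dP}{dt}=\int_{z>0}-2\chi|\nabla y|^2+4E^\circ(\nabla y,\nabla\chi)+\tfrac43y^2\Delta\chi-\chi z\bigl(4|E^\circ|^2+\tfrac13y^2\bigr).
\]
Where $\chi$ is locally constant the integrand is at most $-\chi z|E|^2$. Elsewhere $7\sigma\le z\le9\sigma$, and by \eqref{chi} the first three terms add up to at most $\sigma\chi(20|E^\circ|^2+2y^2)$. So there the integrand is at most $-\sigma\chi|E|^2$. This proves the inequality.

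Near a point with $R=-7\sigma$ we have $\chi=1$, and so $\partial_tR\ge\Delta R+\frac23R(R+6\sigma)$. Hence $R\ge-7\sigma$ persists.

Outside $N_{1/(2\delta)}$, Shi's computation gives $(\partial_t-\chi\Delta)Q\le\chi(\frac12-Q)$ as long as $Q$ is bounded. Indeed, the leading term is $-2\chi\sum_{j=1}^{41}|\nabla^j\Rm|^2$, and every other term contains a derivative of $\chi$ or a low derivative of $\Rm$, which is small with $\sigma$. By the maximum principle, with a cutoff in the wide zone where $\chi=1$, the bound $Q\le1$ persists outside $N_{1/\delta}$. Inside $N_{1/\delta}$, all derivatives of the curvature are bounded at the end of the phase. So there $Q\le1$ away from the new bad set, by interpolation.
\end{proof}

\begin{definition}
An admissible regular orbifold is \emph{$c$-tame} if
\[
R+1\ge c\rho^{-2},\qquad\rho\ge\rho_0,\qquad|\nabla^j\Rm|\le1/\rho_0\quad(j\le20).
\]
It is \emph{prepared} if each of its balls of radius $A$ is $1/A$-close in $C^{32}$ to a ball in a member of $\X$.
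\end{definition}

\subsection{Flowing through singularities}
A prepared orbifold may contain large teardrops, so it need not have a flow in the sense of \cite{KLo}. We build one out of the model flows.

\begin{lemma}\label{mainphase}
There is an absolute $c_0>0$ with the following property. Let $\rho_0$ be small in terms of $S$, let $A$ be large in terms of $\X$, and let $\sigma$ be small. Then a prepared orbifold can be turned into a $c_0$-tame one by a phase of length $1$ together with the following modifications:
\begin{enumerate}
\item cutting necks and thin tori;
\item discarding components of bounded size;
\item changing the metric by a bounded factor near points with $R>1$.
\end{enumerate}
Boundedly many modifications occur near any point. They do not increase $P$ or decrease $\min(R,10)$.
\end{lemma}

\begin{proof}
\emph{Step (i): an approximate flow.} Choose $\Lambda=\Lambda(S)\ge100$ above the threshold of Lemma \ref{noncollapse}. Choose $\Lambda_1\gg\Lambda$ so that in all the flows $\M(X)$, and at all times, points with $R$ comparable to $\Lambda_1$ are modelled on $\kappa$-solutions with accuracy much better than $\delta_0$. By Theorem \ref{quoted}(1) there is $D$ such that every point with $R\le10C_0\Lambda_1$ lies, together with a large neighbourhood, within quasi-parabolic distance $D/2$ of the initial slice.

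For each $x$ in a $1$-net of the orbifold, choose $X_x\in\X$ approximating $B(x,A)$, and take the $D$-ball about the base point of $\M(X_x)$. Suppose $x$ and $y$ are at bounded distance. By Lemma \ref{model} and compactness, the approximate identification of $X_x$ with $X_y$ extends to an approximate isometry between the overlapping parts of the two balls. By uniqueness these maps approximately satisfy the cocycle condition.

The balls have bounded overlap, so they can be glued as in Cheeger's finiteness theorem. That is, we divide them into boundedly many classes of disjoint balls and attach one class at a time, averaging the transition maps in equivariant charts. We obtain a spacetime with a metric $\bar g$ that is locally $\varepsilon$-close to model flows, and whose initial slice is $\varepsilon$-close to the given orbifold. Here $\varepsilon\to0$ as $A\to\infty$.

\emph{Step (ii): compact domains.} We truncate this spacetime much as in \cite{BK}. Divide $[0,1]$ into steps that are short compared with $1/(C_0\Lambda_1)$. For each step we choose a compact domain $\Omega$ on which $R\le C_0\Lambda_1$ initially, bounded by central spheres of necks with $R\ge\Lambda_1$ at their centres. The first domain is the whole initial slice.

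Carry $\Omega$ along worldlines through one step. The curvature increases at each boundary centre. If the model there is a cylinder or its $\Z_2$-quotient, the point is still the centre of a neck, since cylinders shrink without shortening. If it has ceased to be the centre of a neck, there are two cases. Either the adjacent component of $\Omega$ has bounded size, and we discard it. Or the sphere bounds a copy of $B^3$ or $B^3/\Z_n$ of bounded size on the outside, and we add this to $\Omega$. Then we cut at level $\Lambda_1$, removing a stretch of each neck. This gives the next domain.

We regard $\Omega$ as a closed orbifold by capping its boundary necks. Adding a ball is then a modification of type (3).

\emph{Step (iii): an exact flow.} Outside $N_{2/\sigma}$ the model flows are almost flat and static, so we can interpolate from $\bar g$ to the static background chosen earlier. Then $\bar g$ solves \eqref{flow} up to an error $e=O(\varepsilon\chi)$.

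For one step, extend $\bar g$ from $\Omega$ to the double of a slightly larger domain. On the double solve \eqref{flow} with the extra forcing term $(1-\beta)e$, where $\beta$ is a cutoff equal to $1$ on $\Omega$. The background solves this equation up to the small error $\beta e$. So the solution exists for the whole step and stays close to $\bar g$. On $\Omega$ it solves \eqref{flow} exactly. At the end of the step, interpolate back to $\bar g$ where $R$ is comparable to $\Lambda_1$.

The number of steps is fixed, so the total deviation from $\bar g$ is $O(\varepsilon)$ in $C^{31}$. All boundaries and modifications lie where $R>10$. Therefore Lemma \ref{monotone} applies.

\emph{Step (iv): taming.} At time $1$, cut at level $\Lambda$ and cap. By Lemma \ref{noncollapse}, the geometry is now bounded in terms of $S$ alone. Discard the closed components that occur in Lemma \ref{thin}. Among the thin tori provided by that lemma, cut a maximal family disjoint from each other and from the caps.

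The scale $\rho$ varies by an absolute factor on each region involved, and capping changes it by an absolute factor. A path given by Lemma \ref{thin} either survives or runs into a cap, and each cap contains a point with $R\ge c\rho^{-2}$. So, after decreasing $r_0$, every point with $\rho<r_0$ lies within an absolute $\rho^{-2}g$-distance $C$ of a point with $R\ge\rho^{-2}/C\ge100$.

Choose a net $p_i$ of the latter points, in the metric $\rho^{-2}g$. There are cutoff functions $v_i$, with absolute bounds at scale $\rho(p_i)$, which are bounded below within distance $2C$ of $p_i$ and satisfy $\Delta v_i\ge\rho^{-2}v_i$ outside a small ball about $p_i$. For example, mollify a steep convex function of the distance to $p_i$ and use Laplacian comparison. Their supports have bounded overlap.

Multiply the metric by $(1-\eta\sum v_i)^4$, where $\eta$ is a small absolute constant. In the small balls $R$ loses at most half its value. Elsewhere it increases by at least $\eta\rho^{-2}\sum v_i$. The volume form decreases. So $R+1\ge c_0\rho^{-2}$ everywhere, with $c_0$ absolute. All these changes take place near points with $R>1$, so regularity is preserved.
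\end{proof}

Suppose that a $c_0$-tame orbifold is nonempty and has no bad point. Then $\rho\ge\sqrt{c_0}$, and for small $\delta$ Lemma \ref{refill} applies to the metric $\sigma g$. The filling slope has length between an absolute constant and $C\sigma^{-1/2}$, and the torus has area at least $c\sigma^{-1/2}$. So by Lemma \ref{cap}, $\rho$ still has an absolute lower bound after refilling. The result is $c_1$-tame for an absolute $c_1\le c_0$.

\subsection{Removing small teardrops}

\begin{lemma}\label{teardrops}
There is an absolute $S$, and there are $K_j$ depending only on $\rho_0$, with the following property. For every $A$, if $\sigma$ is small, a $c_1$-tame orbifold can be made prepared by two short phases and the following modifications:
\begin{enumerate}
\item inserting cylinders of bounded size along disjoint spheres $F_1,F_2,\dots$;
\item for $j=1,2,\dots$ in turn, erasing a circle that meets $F_j$ once, where $F_j$ is at that moment a teardrop, and then cutting along $F_j$ and adding two balls of bounded size.
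\end{enumerate}
Boundedly many modifications occur near any point. They do not increase $P$, and they preserve local lower bounds on $R$ up to $\sigma^3$.
\end{lemma}

\begin{proof}
\emph{Step (i): minimal spheres.} Run a phase for a time $\tau$, with a mollification of $g$ as background. If $\tau$ is small in terms of $\rho_0$, then $R+1\ge c\rho^{-2}$ persists with $c$ absolute.

We choose surfaces $F_j$ and singular circles $\Sigma_j$ inductively. Let $U$ be the orbifold cut along the surfaces chosen so far, and let $\Sigma'$ be the union of the circles not yet chosen. Inductively, $\partial U$ is minimal and misses $\Sigma'$. Suppose that the underlying manifold of $U$ contains an integral $2$-cycle of area at most $a$ which has odd intersection number with $\Sigma'$. Minimise area in its homology class.

In a chart the minimiser lifts to a boundary which minimises area among invariant competitors. By averaging and the coarea formula it minimises among all competitors. So it is smooth and meets $\Sigma$ orthogonally. Some component $F$ has odd intersection number with $\Sigma'$, and by the maximum principle $F$ misses $\partial U$. Stability and the Gauss--Bonnet theorem give
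\begin{equation}\label{GB}
-7\sigma a\le\int_FR\le4\pi\chi^{\rm orb}(F).
\end{equation}
For small $\sigma$, this forces $F$ to be a teardrop or a football. So it meets $\Sigma'$ exactly once. Add $F$ and the circle of $\Sigma'$ that it meets to the lists. Continue until there is no such cycle.

Each $F$ has absolutely bounded geometry at scale $\rho$, by Schoen's curvature estimate \cite{Sch}. So its diameter is bounded in terms of $a$. Distinct surfaces are assigned distinct circles, so boundedly many pass near any point.

We claim that $R\ge3\sigma$ on $F$. Otherwise let $\sigma\to0$. The phase converges to a Ricci flow with $R\ge0$ for which $R$ vanishes somewhere at time $\tau$. This flow is flat. But a flat orbifold contains no minimal teardrop or football.

Where $\rho$ is below an absolute constant we have $R\ge c\rho^{-2}$. So each small dyadic value of $\rho$ attained on $F$ contributes a definite amount to the integral in \eqref{GB}. That integral is at most $8\pi$. Putting $r=\min_F\rho$, we conclude that
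\begin{equation}\label{onescale}
r\le\rho\le Cr\quad\text{and}\quad R+1\ge cr^{-2}\qquad\text{on }F,
\end{equation}
with absolute constants.

\emph{Step (ii): cylinders.} Let $h$ be the metric of $F$, with curvature $K$. Let $e^u$ be the first eigenfunction of the stability operator $-\Delta+K-\frac12(R+|\mathrm{II}|^2)$. The metric $h+e^{2u}ds^2$ on $F\times\R$ has scalar curvature $2V$, where
\[
V=K-\Delta u-|\nabla u|^2\ge\tfrac12R|_F .
\]
It has absolutely bounded geometry at scale $r$. Insert a long piece of this cylinder along each $F$. Both sides of each seam are minimal, so the seams can be smoothed with an arbitrarily small change in $C^0$ and an arbitrarily small loss in $R$ \cite{BaH}. All this happens where $R>2\sigma$, so $P$ is unchanged.

Before the seams are smoothed, the metric is uniformly Lipschitz in Fermi charts. So it is $C^0$-close to a background whose geometry is bounded in terms of $\rho_0$ alone. Run a second phase for time $\tau$. By Simon's estimates \cite{Sim}, which are local and so apply in orbifold charts, the flow stays $C^0$-close to the background. Where $\chi=1$ it ends with all derivatives bounded in terms of $\rho_0$ and $\tau$. For small $\tau$ it also keeps the lower bounds $R+1\ge cr^{-2}$ and $R+1\ge c\rho^{-2}$ of Step (i), up to a factor $2$.

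Now erase the circles $\Sigma_j$, at a radius depending only on $\rho_0$ and $\tau$. The middle of each cylinder is as close as we like to a flowed and smoothed warped product over a nonsingular sphere, provided the cylinders are long enough. Interpolate to that warped product, and cut there.

\emph{Step (iii): balls.} Let $(h_t,u_t)$ be a smooth path. The metric $h_{s/L}+e^{2u_{s/L}}ds^2$ has scalar curvature $2V+o(1)$ as $L\to\infty$. So it suffices to join our warped product to a neck by a path of controlled geometry along which $V$ keeps its lower bound.

First increase the radius at which the cone points were erased to $cr$, with $c$ absolute. By \eqref{mono} this keeps the lower bound on $V$. The sphere now has absolutely bounded geometry at scale $r$. Then run $\partial_th=-2Kh$ and $\partial_tu=\Delta u$. The maximum of $|\nabla u|$ does not increase, and
\[
(\partial_t-\Delta)V=2K^2-2K\Delta u+2|\nabla^2u|^2\ge K^2+(K-\Delta u)^2\ge0 .
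\]
The initial isoperimetric profile dominates that of a Rosenau solution with the same area and with waist a small absolute multiple of $r$. By Andrews and Bryan \cite{AnB} this domination persists, and it bounds $K$ above by the maximum curvature of that solution. Also $\min K$ does not decrease. So the geometry stays absolutely bounded at scale $r$ until the sphere is almost round, with radius comparable to $r$. We have reached a neck, and we cap it.

The new exterior is a union of connected summands of the old one, so the orbifold is admissible.

\emph{Step (iv): the result is prepared.} By \eqref{onescale} and the constructions above, the orbifold is covered with bounded overlap by sets which are bilipschitz to balls of various radii $r\le1$ in $\R^3/\Z_n$, and on which $R+1\ge cr^{-2}$. All these constants are absolute. Adding the Euclidean Sobolev inequalities gives \eqref{sob} with an absolute $S$. Every pointed limit as $\sigma\to0$ has $R\ge0$ and satisfies bounds $K_j$ that do not depend on $a$.

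Suppose that a ball of radius $A'$ contains a teardrop. By bounded geometry there is then a cycle nearby, of area at most $C(A')$, with odd intersection number with $\Sigma'$. It is far from the added balls, because $\Sigma'$ misses the long cylinders. Collapsing the cylinders gives such a cycle in $U$, of area at most $C'(A')$, where $C'$ does not depend on $a$. This is impossible if $a\ge C'(A')$. So the pointed limits as $\sigma\to0$ and then $a\to\infty$ lie in $\X$. By compactness the orbifold is prepared when $a$ is large and $\sigma$ is small.
\end{proof}

\subsection{The total size}
Start with a $c_0$-tame orbifold $O$, and repeat the following \emph{round} until nothing is left. If there is no bad point, refill a circle. Then apply Lemma \ref{teardrops} and Lemma \ref{mainphase}. All constants are now fixed, so every orbifold that occurs has uniformly bounded geometry.

\begin{theorem}\label{linear}
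The process ends. The sum of $b$ over all phases is at most $C\vol(O)$.
\end{theorem}

\begin{proof}
The potential starts at most $C\vol(O)$, is nonnegative, and decreases by a sum of nonnegative local contributions. We show that every bad point $p$ at the start of a phase is within a bounded distance and a bounded number of rounds of either the initial orbifold or a place where $P$ loses a definite amount. By bounded geometry, this proves the bound.

If $R(p)\le\sigma$, then $z|E|^2$ is bounded below on a definite parabolic neighbourhood of $p$. So Lemma \ref{monotone} gives the loss.

Let $R(p)>\sigma$. Consider a ball of large bounded radius about $p$, and still larger balls about its ancestors at the starts of the preceding phases. We may assume that none of them contains a bad point with $R\le\sigma$. By connectedness, each ball then either has $R>\sigma$ throughout or has no bad point.

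Suppose that a ball without bad points is followed by one with $R>\sigma$. The flow barely changes the middle of the first ball. So a modification raised $R$ from about $-6\sigma$ to above $0$ on a set of definite volume, and $P$ lost a definite amount.

It remains to see that the balls cannot all have $R>\sigma$ for many rounds. On such balls $\chi=1$ and $\partial_tR\ge\Delta R+\frac23R^2$. Apply the maximum principle with a cutoff. A lower bound $\mu\in[\sigma,9]$ on a large ball becomes $\mu+\sigma^2/2$ on a smaller ball after one round. If $\mu\ge9$, nothing in the smaller ball survives the round. This proves the claim.

Every round contains a phase with a bad point, so the process ends.
\end{proof}

\section{Bound on the number of triangulations}

We attach an orbifold to a triangulation, record its history in a graph, and count the graphs that can occur.

\begin{lemma}\label{start}
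A triangulation of a link complement with $m$ tetrahedra gives a connected $c_0$-tame orbifold of volume $O(m)$. The orbifold contains a labelled cell complex from which the triangulation can be read off. The cells have bounded diameter, and boundedly many of them meet any unit ball.
\end{lemma}

\begin{proof}
Take a $0$-handle for each tetrahedron, a $1$-handle for each face and a $2$-handle for each edge. A $2$-handle is a polygon times an interval, and we triangulate the polygon in a zigzag. This gives a cell complex of bounded valence with $O(m)$ cells, which we label by the type of their handles. It is the link exterior with some balls removed. Give it a smooth metric of bounded geometry.

Each boundary component is a sphere or a torus. Write its metric as $r^{-2}g_0$. For a torus take $g_0$ flat with systole $1$. For a sphere take $g_0$ round, normalised by sending three well separated points to three fixed points. Small discs of a fixed radius are mapped univalently, and in the spherical case they omit two of the three points. So by the theorems of Montel and Koebe, $r$ is bounded and uniformly Lipschitz for $g_0$.

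Attach the unit ball, or $T^2\times[0,1]$, with the Euclidean metric divided by $\hat r^2$. Here $\hat r$ is a smoothing of $r+t$, and $t$ is the distance from the attaching surface. This has bounded geometry. Its volume is at most $C\int r^{-2}dA_0$, which is a constant times the area of the boundary component. Close each remaining torus with a flat solid torus of cone angle $2\pi/n$ whose meridian is a shortest slope. Finally smooth the seams and scale up by a large constant.
\end{proof}

Run the process from this orbifold. Fix $\epsilon$ much smaller than all the scales that occur.

\begin{definition}
At each moment we keep a finite set of \emph{ordinary} vertices in the orbifold and a finite set of \emph{singular} vertices on $\Sigma$. A vertex is created at any point that is at distance at least $\epsilon$ from all living vertices of its kind. Vertices follow worldlines. A vertex dies when $\int\chi\,dt$ along its worldline reaches a small constant, or when a modification affects it.

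The \emph{history graph} $H$ has all these vertices. Two are adjacent if at some moment both are alive and within distance $10\epsilon$. At each modification we also join the old vertices to the new and surviving vertices within a suitable bounded distance.

The living singular vertices form one cycle for each singular circle. When an arc of a cycle is replaced, triangulate the strip between the old and new arcs by edges of $H$. When a football is cut, insert a band. The union of the cycles, strips and bands is the \emph{trace}.
\end{definition}

Since $|\partial_tg|\le C\chi$, living vertices of one kind are $\epsilon/2$-separated. Since $\chi$ is locally constant up to a factor $2$, nearby vertices age at comparable rates. So $H$ has bounded degree.

By \eqref{cost} and Theorem \ref{linear}, $O(m)$ vertices die of age. Every modification other than discarding takes place within bounded distance of a bad point of the current or the next phase, so these kill $O(m)$ vertices. The discarded components have bounded size, and their number is at most one more than the number of cuts. So $H$ has $O(m)$ vertices.

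\begin{lemma}\label{planar}
There is a constant $L$ such that $H$ is obtained from a planar spanning subgraph by adding edges one at a time, each joining two vertices that are already at distance at most $L$.
\end{lemma}

\begin{proof}
We build $H$ backwards in time. The planar subgraph consists of the trace and some \emph{chosen} edges, and every other edge must close a cycle of bounded length. For the part already built we maintain three properties.
\begin{enumerate}
\item[(a)] Its components correspond to those of the current orbifold.
\item[(b)] The chosen edges form a forest once the components of the trace are contracted.
\item[(c)] Each component of the trace, slightly thickened, is a planar surface having its current cycles among its boundary circles.
\end{enumerate}
At the end, (b) and (c) give planarity.

An ordinary vertex that reappears is attached by one chosen edge to a nearby vertex already built. A singular vertex that reappears on an existing circle is attached through the trace. If the topology does not change, the remaining edges close bounded cycles, because nearby living vertices are joined by bounded paths. We now undo the changes of topology.

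\emph{A discarded component.} It has bounded size. Its cycles start new components of the trace, and we connect it by a tree of chosen edges.

\emph{A cut along a torus or a nonsingular sphere.} The surface lies in the exterior, so by admissibility it separates. By (a) we may join its two sides by one chosen edge. The other edges then close bounded cycles, since the surface has bounded size.

\emph{A cut along a football.} The band joins the two sides, so no edge needs to be chosen. Suppose that the football meets one circle twice. Its annulus in the exterior extends, along the boundary torus, to a closed surface in $S^3$. So the football separates, and the band joins different components. If instead the football meets two circles, the cut merges them into one. Undoing the cut attaches a band to one boundary circle and splits it in two. In both cases (b) and (c) persist.

\emph{A refilled circle.} Its cycle starts a new component of the trace. Attach it by one chosen edge. Then go around the cycle: each further edge to the nearby vertices closes a bounded cycle.

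\emph{An erased circle and the cut along its teardrop.} Treat these together, as in the previous case, starting on one side of the cut and following the circle to the other side. The circle crosses the teardrop exactly once, so its own edge at the crossing joins the two sides. The remaining edges close bounded cycles.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Colour $H$ with boundedly many colours so that distinct vertices within distance $L+1$ have different colours. Label each vertex by its colour and by the set of colours of its neighbours.

The labelled planar subgraph of Lemma \ref{planar} determines $H$. Indeed, repeatedly join $u$ to $v$ whenever they are within distance $L$ and the colour of $v$ is in the set of $u$. By the choice of colouring this adds only edges of $H$, and by Lemma \ref{planar} it adds all of them. There are at most $C^m$ planar graphs with $O(m)$ vertices \cite{Tut}, and at most $C^m$ labellings of each. So at most $C^m$ graphs $H$ occur, after increasing $C$.

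Assign each cell of the complex in Lemma \ref{start} to a nearby initial vertex. Each vertex receives boundedly many cells, and incident cells go to vertices at bounded distance in $H$. So the complex, and with it the triangulation, is specified by $H$ and a bounded amount of information at each vertex. This leaves at most $C^m$ possibilities for each $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A knot is determined by its complement, up to mirror image \cite{GL}. This gives the first statement. For the second, remove the cusps from a hyperbolic manifold of volume at most $V$ and systole at least $s$. What remains has geometry bounded in terms of $s$, so it has a triangulation with at most $C(s)V$ tetrahedra. Cone each boundary torus to an ideal vertex and apply Theorem \ref{main2}.
\end{proof}

\begin{thebibliography}{BGLM02}

\bibitem[AB20]{AdB} K.~Adiprasito and B.~Benedetti. A Cheeger-type exponential bound for the number of triangulated manifolds. {\em Ann. Inst. Henri Poincar\'e D}, 7, 2020.

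\bibitem[ADJ91]{ADJ} J.~Ambj{\o}rn, B.~Durhuus and T.~Jonsson. Three-dimensional simplicial quantum gravity and generalized matrix models. {\em Modern Phys. Lett. A}, 6, 1991.

\bibitem[AB10]{AnB} B.~Andrews and P.~Bryan. Curvature bounds by isoperimetric comparison for normalized Ricci flow on the two-sphere. {\em Calc. Var. Partial Differential Equations}, 39, 2010.

\bibitem[BK22]{BK} R.~Bamler and B.~Kleiner. Uniqueness and stability of Ricci flow through singularities. {\em Acta Math.}, 228, 2022.

\bibitem[BH23]{BaH} C.~B\"ar and B.~Hanke. Boundary conditions for scalar curvature. In {\em Perspectives in scalar curvature}, vol.~2. World Scientific, 2023.

\bibitem[BZ11]{BZ} B.~Benedetti and G.~M. Ziegler. On locally constructible spheres and balls. {\em Acta Math.}, 206, 2011.

\bibitem[BH96]{BH} S.~Bleiler and C.~Hodgson. Spherical space forms and Dehn filling. {\em Topology}, 35, 1996.

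\bibitem[BLP05]{BLP} M.~Boileau, B.~Leeb and J.~Porti. Geometrization of 3-dimensional orbifolds. {\em Ann. of Math.}, 162, 2005.

\bibitem[BGLM02]{BGLM} M.~Burger, T.~Gelander, A.~Lubotzky and S.~Mozes. Counting hyperbolic manifolds. {\em Geom. Funct. Anal.}, 12, 2002.

\bibitem[CP21]{CP} G.~Chapuy and G.~Perarnau. On the number of coloured triangulations of $d$-manifolds. {\em Discrete Comput. Geom.}, 65, 2021.

\bibitem[CY75]{CY} S.-Y. Cheng and S.-T. Yau. Differential equations on Riemannian manifolds and their geometric applications. {\em Comm. Pure Appl. Math.}, 28, 1975.

\bibitem[DJ95]{DJ} B.~Durhuus and T.~Jonsson. Remarks on the entropy of 3-manifolds. {\em Nuclear Phys. B}, 445, 1995.

\bibitem[Fox48]{Fox} R.~H. Fox. On the imbedding of polyhedra in 3-space. {\em Ann. of Math.}, 49, 1948.

\bibitem[GL89]{GL} C.~McA. Gordon and J.~Luecke. Knots are determined by their complements. {\em J. Amer. Math. Soc.}, 2, 1989.

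\bibitem[Gro00]{Gro} M.~Gromov. Spaces and questions. {\em Geom. Funct. Anal.}, Special Volume, Part I, 2000.

\bibitem[KR20]{KR} T.~Kalelkar and S.~Raghunath. Bounds on Pachner moves and systoles of cusped 3-manifolds. arXiv:2007.02781.

\bibitem[KL14]{KLo} B.~Kleiner and J.~Lott. Geometrization of three-dimensional orbifolds via Ricci flow. {\em Ast\'erisque}, 365, 2014.

\bibitem[KL17]{KL} B.~Kleiner and J.~Lott. Singular Ricci flows I. {\em Acta Math.}, 219, 2017.

\bibitem[Lai21]{Lai} Y.~Lai. Producing 3d Ricci flows with non-negative Ricci curvature via singular Ricci flows. {\em Geom. Topol.}, 25, 2021.

\bibitem[Loh99]{Loh} J.~Lohkamp. Scalar curvature and hammocks. {\em Math. Ann.}, 313, 1999.

\bibitem[MS15]{MS} C.~Mantoulidis and R.~Schoen. On the Bartnik mass of apparent horizons. {\em Classical Quantum Gravity}, 32, 2015.

\bibitem[Per02]{P1} G.~Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.

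\bibitem[Per03]{P2} G.~Perelman. Ricci flow with surgery on three-manifolds. arXiv:math/0303109.

\bibitem[Sch83]{Sch} R.~Schoen. Estimates for stable minimal surfaces in three-dimensional manifolds. In {\em Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, 1983.

\bibitem[Sim02]{Sim} M.~Simon. Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature. {\em Comm. Anal. Geom.}, 10, 2002.

\bibitem[STT92]{STT} D.~Sleator, R.~Tarjan and W.~Thurston. Short encodings of evolving structures. {\em SIAM J. Discrete Math.}, 5, 1992.

\bibitem[Tut63]{Tut} W.~T. Tutte. A census of planar maps. {\em Canad. J. Math.}, 15, 1963.

\bibitem[Yan92]{Yan} D.~Yang. Convergence of Riemannian manifolds with integral bounds on curvature I. {\em Ann. Sci. \'Ecole Norm. Sup.}, 25, 1992.

\end{thebibliography}

\end{document}
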